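\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\def\dpf{\mathrm{D}^{\mathrm{pf}}}
\def\dqc{\mathrm{D}_{\mathrm{qc}}}
\def\Th{\mathbf{Th}}
\def\Loc{\mathbf{Loc}}
\def\tSpec{\mathrm{Spec}_\triangle}
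\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Lattices of thick subcategories and reconstruction]{Lattices of thick subcategories and the reconstruction of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification.} 14A15, 14E05, 14F08, 18G80}
\thanks{{\em Key words and phrases.} Albanese morphism, Balmer spectrum, localizing subcategory, perfect derived category, thick subcategory, triangular spectrum}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of general type and of dimension at least two whose Albanese morphism is finite.
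We prove that the thick subcategories of $\dpf(X)$, regarded only as an abstract partially ordered set, determine the scheme $X$ among all smooth projective varieties.
A birational version holds when the general Albanese fiber has dimension at most one, and so applies to all irregular surfaces of general type.
We also show that the Bondal--Orlov reconstruction theorem remains true in dimension at least two when the derived equivalence is replaced by an isomorphism of the lattices of localizing subcategories which respects the compactly generated ones.
\end{abstract}

\maketitle

\section{Introduction}

The {\it reconstruction problem} asks how much of a scheme $X$ can be recovered from its perfect derived category $\dpf(X)$.
By Mukai's duality for abelian varieties \cite{Muk}, the triangulated category does not always determine $X$.
The tensor triangulated category does: Thomason \cite{Tho} showed that the lattice of thick {\it ideals} encodes the Zariski topology, and Balmer \cite{Bal05} recovered the scheme as the spectrum of prime thick ideals.

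Without the tensor product, what remains of this construction is the lattice $\Th(X)$ of {\it all} thick subcategories of $\dpf(X)$.
Matsui's {\it triangular spectrum} \cite{Mat21,Mat23} is a topological space built from this lattice, and it contains $X$ as an open subset \cite{IM}; see \cite{GS} for related constructions.
The difficulty is to recognize that subset.
When the canonical bundle is ample or anti-ample, it is the fixed locus of the Serre functor.
This has led to new proofs of the Bondal--Orlov theorem \cite{BO} by Hirano--Ouchi \cite{HO}, Matsui \cite{Mat23} and Ito--Matsui \cite{IM}.
Each of these proofs starts from a triangle equivalence, which is needed to transport the Serre functor.

We ask whether the lattice alone determines the variety, as the lattice of ideals determines its topology.
An isomorphism of lattices acts neither on objects nor on morphisms, and has no evident compatibility with Serre functors.
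Nor can one appeal to a classification.
Among projective varieties of positive dimension, $\Th(X)$ is fully understood only for the projective line and elliptic curves \cite{Ste}, and it already involves wild quivers for curves of higher genus \cite{EL}.
Our main result gives an affirmative answer for a large class of varieties in every dimension at least two.

\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $X$ and $Y$ be smooth complex projective varieties, where $X$ is of general type and $\dim X\ge 2$.
Let $a:X\to\Alb X$ be the Albanese morphism, and let $\varphi:\Th(Y)\to\Th(X)$ be an isomorphism of partially ordered sets.
\begin{enumerate}[\rm(1)]
\item
If $a$ is finite, then $X$ and $Y$ are isomorphic as schemes, and $\varphi$ restricts to a bijection between the thick ideals.
\item
If $\dim a(X)\ge\dim X-1$ and $Y$ is not uniruled, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
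\end{thm}

\noindent
Part (1) applies to products of curves of genus at least two and to smooth subvarieties of general type of abelian varieties.
Part (2) applies to every irregular surface of general type.
The isomorphisms need not be $\CC$-linear, because conjugating $X$ by an automorphism of $\CC$ does not change $\Th(X)$.

The Serre functor is replaced in the proof by the connected group $\Pic^0(X)$.
We show that classical generation is preserved under specialization (Proposition \ref{spec}), and deduce the following rigidity theorem, which holds for all varieties $X$.

\begin{thm}[Theorem \ref{rigid}]\label{intro2}
Let $X$ and $Y$ be smooth complex projective varieties with $\dim Y\ge2$, and let $\varphi:\Th(Y)\to\Th(X)$ be an isomorphism.
Then the image under $\varphi$ of the Balmer spectrum of $Y$ is stable under $\Aut^0(X)\times\Pic^0(X)$.
The induced action on $Y$ is by automorphisms of schemes.
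\end{thm}

\noindent
If $\varphi$ comes from an equivalence, this follows from Rouquier's theorem on the invariance of $\Aut^0\times\Pic^0$ \cite{Rou11}.
It is also analogous to the theorem of Kawatani--Okawa \cite{KO} that semiorthogonal decompositions are stable under this group.
To pass from topological spaces to schemes, we use the theorem of Koll\'ar--Lieblich--Olsson--Sawin \cite{KLOS}, as Hirano and Ouchi did.
We need it in the quasi-projective form proved by Castle--O'Gorman \cite{CO}.

The hypothesis on the Albanese morphism can be dropped if $\varphi$ extends to the lattice $\Loc(X)$ of localizing subcategories of the unbounded derived category $\dqc(X)$.

\begin{thm}[Theorem \ref{main2}]\label{intro3}
Let $X$ and $Y$ be smooth complex projective varieties with $\dim X\ge2$.
Assume that there is an order isomorphism $\Loc(Y)\cong\Loc(X)$ which restricts to a bijection between the subcategories generated by perfect complexes.
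\begin{enumerate}[\rm(1)]
\item
If $\omega_X$ or $\omega_X^{-1}$ is ample, then $X$ and $Y$ are isomorphic as schemes.
\item
If $\omega_X$ or $\omega_X^{-1}$ is big, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
\end{thm}

\noindent
For isomorphisms induced by derived equivalences, (1) is due to Bondal--Orlov \cite{BO} and (2) to Kawamata \cite{Kaw}.
We do not know whether $\Th(X)$ alone suffices in Theorem \ref{intro3}.
Our method for Theorem \ref{intro1} does not answer this for simply connected varieties.

Section 2 collects the facts on thick subcategories and on semilinear automorphisms that we use.
Section 3 studies thick subcategories in families and contains the proof of Theorem \ref{intro2}.
Theorem \ref{intro1} is proved in Section 4, and Theorem \ref{intro3} in Section 5.

\section{Preliminaries}

We first fix our terminology.

\begin{conv}
\begin{enumerate}[\rm(1)]
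\item
A {\it variety} is an integral separated scheme of finite type over $\CC$.
The letters $X$ and $Y$ always denote smooth projective varieties of positive dimension.
A property holds for a {\it very general} closed point if it holds outside a countable union of proper closed subsets.
\item
An isomorphism of schemes between varieties is {\it semilinear} if it covers an automorphism of $\Spec\CC$.
Two varieties are {\it birational as schemes} if there is a semilinear isomorphism between nonempty open subsets of them.
\item
All functors are derived, and $\Hom^*(M,N):=\bigoplus_i\Hom(M,N[i])$.
We write $\gen{N}$ for the smallest thick subcategory containing $N$, and call such subcategories {\it finitely generated}.
The join of two subcategories is denoted by $\vee$.
\item
We set $G_X:=\Aut^0(X)\times\Pic^0(X)$ and identify this connected algebraic group with its group of closed points.
It acts on $\Th(X)$ through the functors $N\mapsto f_*N\otimes\alpha$ for $(f,\alpha)\in G_X$.
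\end{enumerate}
\end{conv}

Two properties of a connected complex algebraic group $G$ will be used repeatedly.
First, a subgroup which contains the very general elements is all of $G$, since every element is a product of two very general ones.
Second, $G$ has no proper subgroup of finite index, since it is generated by analytic one-parameter subgroups, and these are divisible.

\subsection{Thick subcategories and spectra}

For a specialization-closed subset $W\subseteq X$, let $\dpf_W(X)$ be the subcategory of perfect complexes supported in $W$.
For $x\in X$, let $\cS_X(x)$ be the subcategory of perfect complexes whose support does not contain $x$.
Thus $\dpf_W(X)=\bigcap_{x\notin W}\cS_X(x)$.
The following facts are standard.

\begin{thm}\label{std}
\begin{enumerate}[\rm(1)]
\item {\rm(\cite[Theorem 3.15]{Tho})}
The map $W\mapsto\dpf_W(X)$ is an order isomorphism from the specialization-closed subsets of $X$ to the thick ideals of $\dpf(X)$.
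\item {\rm(\cite[Theorem 6.8]{Rou08})}
If $W$ is closed, then $\dpf_W(X)$ is finitely generated.
\item {\rm(\cite[Theorem 1.5]{Nee92a})}
If $W$ is a finite set of closed points, then every thick subcategory of $\dpf_W(X)$ has the form $\dpf_{W'}(X)$ with $W'\subseteq W$.
\item {\rm(\cite[Theorem 4]{Orl})}
If $H$ is a very ample line bundle, then $\bigoplus_{i=0}^{\dim X}H^{\otimes i}$ generates $\dpf(X)$.
In particular, a thick subcategory stable under tensoring with an ample line bundle is an ideal.
\end{enumerate}
\end{thm}

\begin{dfn}[\cite{Mat21,Mat23}]
A proper thick subcategory $\cP\subsetneq\dpf(X)$ is {\it prime} if there is a smallest thick subcategory strictly containing it.
The {\it triangular spectrum} $\tSpec(X)$ is the set of prime thick subcategories.
The sets $\{\cP\mid\gen{N}\subseteq\cP\}$, for $N\in\dpf(X)$, form a basis of its topology.
\end{dfn}

By \cite[Theorem 2.12]{Mat23}, the prime thick subcategories which are ideals are exactly the $\cS_X(x)$, and $\cS_X:X\to\tSpec(X)$ is a homeomorphism onto its image.
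The next lemma is essentially contained in the proof of \cite[Theorem 3.2]{IM}.

\begin{lem}\label{ample}
Let $D\subseteq X$ be an effective ample divisor.
\begin{enumerate}[\rm(1)]
\item
Every thick subcategory $\cB\supseteq\dpf_D(X)$ is an ideal.
Hence these subcategories form a distributive lattice, and for each $x\in X$ we have either $\cB\subseteq\cS_X(x)$ or $\dpf_{\overline{\{x\}}}(X)\subseteq\cB$.
\item
The primes containing $\dpf_D(X)$ are the $\cS_X(x)$ with $x\notin D$.
In particular, $\cS_X(X)$ is open in $\tSpec(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N\in\cB$, the cone of $N\to N\otimes\cO_X(D)$ is supported on $D$.
So $\cB$ is stable under tensoring with $\cO_X(D)$, and is an ideal.
The other assertions follow from Theorem \ref{std}(1),(2) and the description of the prime ideals above.
\end{proof}

The finitely generated thick subcategories are the compact elements of the complete lattice $\Th(X)$.
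An isomorphism $\varphi:\Th(Y)\to\Th(X)$ therefore preserves them, and restricts to a homeomorphism $\tSpec(Y)\cong\tSpec(X)$.
Given $\varphi$, we write
$$
\cP_y:=\varphi(\cS_Y(y)),\qquad \cB_W:=\varphi(\dpf_W(Y)),\qquad Y^\varphi:=\{\cP_y\mid y\in Y\}.
$$
Thus $Y^\varphi$ is an open subset of $\tSpec(X)$ homeomorphic to $Y$, and $\cB_W=\bigcap_{y\notin W}\cP_y$.

\subsection{Semilinear automorphisms}

The following is the case of smooth complex varieties of the main theorem of Castle--O'Gorman \cite{CO}.
The projective case is due to Koll\'ar--Lieblich--Olsson--Sawin \cite{KLOS}.

\begin{thm}\label{top}
Let $U$ and $V$ be smooth quasi-projective varieties of dimension at least two.
Every homeomorphism $U\to V$ of Zariski topological spaces is induced by a semilinear isomorphism.
\end{thm}

\begin{rem}\label{unique}
This isomorphism is unique.
Indeed, let $\theta$ be a semilinear automorphism of $U$ which fixes every point, and let $u$ be a nonconstant regular function on an open subset.
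Then $\theta^*u-u$ vanishes on the Zariski dense set $u^{-1}(\QQ)$.
Such functions $u$ generate the function field, so $\theta$ is the identity.
\end{rem}

A group acting on $Y$ semilinearly may move the constants.
The next lemma shows that it still preserves many closed subsets, provided it has no finite quotients.

\begin{lem}\label{field}
Let $\Gamma$ be a group with no proper subgroup of finite index, acting on $Y$ by semilinear automorphisms.
Then there are an algebraically closed subfield $k\subseteq\CC$ and a model $Y\cong Y_k\times_k\Spec\CC$ such that every closed subset of $Y$ which is defined over $k$ and stable under $\Aut^0(Y)$ is stable under $\Gamma$.
\end{lem}

\begin{proof}
By assumption, $\Gamma$ acts trivially on every finite $\Gamma$-set.
It acts on $\CC=H^0(Y,\cO_Y)$; let $k$ be the fixed field.
The roots of a nonzero polynomial over $k$ form a finite $\Gamma$-set, so $k$ is algebraically closed.
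The group $N^1(Y)$ of line bundles modulo numerical equivalence is free of finite rank.
As $\Gamma$ acts trivially on $N^1(Y)/mN^1(Y)$ for all $m>0$, it acts trivially on $N^1(Y)$.

Fix an embedding $Y\subseteq\PP^r$ with hyperplane class $h\in N^1(Y)$.
The closed embeddings $e:Y\to\PP^r$ over $\CC$ with $e^*\cO(1)$ of class $h$ are parametrized by a scheme of finite type.
Their images therefore form a constructible set $O$ of $\CC$-points of a Hilbert scheme, which is projective over $\QQ$.
If $\gamma\in\Gamma$ covers the automorphism $\sigma_\gamma$ of $\Spec\CC$, then $(1\times\sigma_\gamma)\circ e\circ\gamma^{-1}$ is again such an embedding.
Hence $O$ and its closure $\overline O$ are stable under all $\sigma_\gamma$, and $\overline O$ is defined over $k$.
The $k$-points of $\overline O$ are dense, so one of them lies in $O$.
This gives a model $Y_k$.

Now write $\gamma=g_\gamma\circ(1\times\sigma_\gamma)$ with $g_\gamma$ an automorphism over $\CC$.
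Then $g_\gamma$ preserves the numerical class of an ample line bundle defined over $k$.
The automorphisms with this property form an algebraic group over $k$, whose identity component is $\Aut^0(Y)$.
Its group of components is finite, and $\Aut(\CC/k)$ acts trivially on it.
So sending $\gamma$ to the component of $g_\gamma$ is a homomorphism to a finite group, and is trivial.
Thus $g_\gamma\in\Aut^0(Y)$ for all $\gamma$, which proves the lemma.
\end{proof}

\section{Thick subcategories in families}

This section contains two results on families of perfect complexes, and their application to the action of $G_X$.
Both use the following form of Bousfield localization.

\begin{lem}\label{bous}
Let $M,N\in\dpf(X)$ with $M\notin\gen N$.
Then there is an object $V\in\dqc(X)$ which is a homotopy colimit of a sequence of perfect complexes and satisfies $\Hom^*(N,V)=0$ and $\Hom(M,V)\ne0$.
\end{lem}

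\begin{proof}
Put $M_0:=M$, and let $M_{i+1}$ be the cone of the evaluation morphism $\Hom^*(N,M_i)\otimes_\CC N\to M_i$.
Let $V$ be the homotopy colimit of the $M_i$.
Since $N$ is compact, $\Hom^*(N,V)=0$.
If $M\to V$ were zero, then so would be $M\to M_i$ for some $i$.
Then $M$ would be a direct summand of the fiber of $M\to M_i$, which lies in $\gen N$.
\end{proof}

For $\cN\in\dpf(X\times S)$ and a closed point $s\in S$, we denote by $\cN_s\in\dpf(X)$ the derived fiber.

\begin{prop}\label{spec}
Let $S$ be a variety, $\cN\in\dpf(X\times S)$ and $M\in\dpf(X)$.
If $M\notin\gen{\cN_{s_0}}$ for one closed point $s_0\in S$, then $M\notin\gen{\cN_s}$ for very general $s\in S$.
\end{prop}

\begin{proof}
The data $X,S,\cN,M$ are defined over a countable algebraically closed subfield $k\subseteq\CC$.
A very general $s$ lies over the generic point of the model $S_k$.
Fix such an $s$, which we may assume different from $s_0$.
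Choose a morphism from a smooth connected curve to $S$ whose image contains $s_0$ and $s$.
Completing the curve at a point over $s_0$ gives a morphism $\Spec R\to S$, where $R=\CC[[t]]$.
It sends the closed point to $s_0$.
Moreover, for $K=\CC((t))$, the image of $\Spec K\to S_k$ is the generic point.
We indicate base change by subscripts.

By Lemma \ref{bous}, there is $V\in\dqc(X)$ with $\Hom^*(\cN_{s_0},V)=0$ and $E:=\Hom(M,V)\ne0$.
Set $V_n:=V\otimes_\CC R/(t^n)\in\dqc(X_R)$, and let $\widehat V$ be the homotopy limit of the $V_n$ in $\dqc(X_R)$.
By adjunction, $\Hom^*(\cN_R,V_1)=\Hom^*(\cN_{s_0},V)=0$.
Each $V_n$ is an iterated extension of copies of $V_1$, so $\Hom^*(\cN_R,\widehat V)=0$.
On the other hand, $\Hom^*(M_R,V_n)=\Hom^*(M,V)\otimes_\CC R/(t^n)$, and the transition maps are surjective.
The Milnor exact sequence gives $\Hom(M_R,\widehat V)=E[[t]]$.
Restricting to $X_K$ inverts $t$ on morphisms out of perfect complexes, and we obtain
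$$
\Hom^*(\cN_K,\widehat V_K)=0,\qquad \Hom(M_K,\widehat V_K)=E[[t]][t^{-1}]\neq0.
$$
Both properties persist under any field extension $K\subseteq\Omega$.
Hence $M_\Omega\notin\gen{\cN_\Omega}$ for every such $\Omega$.

The function field of $S_k$ embeds into $K$, and into $\CC$ by means of $s$.
Let $\Omega$ be a common extension of $K$ and $\CC$ over this function field.
Then the pair $(M_\Omega,\cN_\Omega)$ is also a base change of the pair $(M,\cN_s)$.
Therefore $M\notin\gen{\cN_s}$.
\end{proof}

For $N\in\dpf(X)$, the complexes $N\oplus gN$ with $g\in G_X$ are the fibers of a perfect complex on $X\times G_X$.
Applying Proposition \ref{spec} at the identity element, we get the following.

\begin{cor}\label{move}
If $M\notin\gen N$, then $M\notin\gen{N\oplus gN}$ for very general $g\in G_X$.
\end{cor}

\begin{cor}\label{max}
Let $\cB\subsetneq\cC$ be finitely generated thick subcategories of $\dpf(X)$ with no thick subcategory strictly between them.
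If $\cC$ is stable under $G_X$, then so is $\cB$.
\end{cor}

\begin{proof}
For very general $g$, Corollary \ref{move} gives $\cB\subseteq\cB\vee g\cB\subsetneq\cC$, and hence $g\cB\subseteq\cB$.
The same holds for $g^{-1}$.
So the stabilizer of $\cB$ contains the very general elements of $G_X$.
\end{proof}

The second result says that finitely generated subcategories are closed under integration of families.
Its proof uses Amitsur's trick of comparing countable and uncountable dimensions.

\begin{prop}\label{int}
Let $S$ be a smooth projective variety, and let $p,q$ be the projections from $X\times S$ to $X$ and $S$.
Let $N\in\dpf(X)$ and $\cN\in\dpf(X\times S)$, and assume that $\cN_s\in\gen N$ for every closed point $s$.
Then $p_*(\cN\otimes q^*E)\in\gen N$ for every $E\in\dpf(S)$.
\end{prop}

\begin{proof}
Suppose that $M:=p_*(\cN\otimes q^*E)$ does not lie in $\gen N$, and take $V$ as in Lemma \ref{bous}.
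Put $\cH:=q_*(\cN^\vee\otimes p^*V)$.
By Grothendieck duality,
$$
0\ne\Hom(M,V)\cong\Hom(E,\cH\otimes\omega_S[\dim S]).
$$
So $\cH$ is nonzero on some affine open subset $\Spec R$ of $S$, to which we restrict.
By base change, the fiber of $\cH$ at a closed point $s$ computes $\Hom^*(\cN_s,V)$, which is zero.

Let $\mathfrak p$ be maximal among the ideals of $R$ with $\cH\otimes R/\mathfrak p\ne0$.
A prime filtration of $R/\mathfrak p$ shows that $\mathfrak p$ is prime, and we have just seen that it is not a maximal ideal.
For $r\notin\mathfrak p$, the cone of multiplication by $r$ on $\cH\otimes R/\mathfrak p$ is $\cH\otimes R/(\mathfrak p,r)=0$.
Thus the cohomology of $\cH\otimes R/\mathfrak p$ is a nonzero vector space over the fraction field of $R/\mathfrak p$, and has uncountable dimension over $\CC$.
But $\cH$ is a homotopy colimit of a sequence of perfect complexes, so this dimension is at most countable.
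This is a contradiction.
\end{proof}

For admissible subcategories, the next statement goes back to Pirozhkov \cite{Pir}.

\begin{cor}\label{alb}
Let $a:X\to A$ be the Albanese morphism.
A finitely generated thick subcategory of $\dpf(X)$ which is stable under $\Pic^0(X)$ is stable under tensoring with $a^*E$ for every $E\in\dpf(A)$.
If $a$ is finite, it is an ideal.
\end{cor}

\begin{proof}
Let $N$ be a generator, and let $P$ be the Poincar\'e bundle on $A\times\Pic^0(A)$.
Proposition \ref{int} applies to $\cN:=p^*N\otimes(a\times1)^*P$.
By base change and the projection formula, it shows that $N\otimes a^*\Phi_P(E')\in\gen N$ for every $E'\in\dpf(\Pic^0(A))$.
The Fourier--Mukai functor $\Phi_P$ is an equivalence \cite{Muk}, which gives the first assertion.
If $a$ is finite, then the pullback of an ample line bundle is ample, and Theorem \ref{std}(4) applies.
\end{proof}

We can now prove the rigidity theorem.
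Its last step is modeled on Weil's regularization of birational group actions.

\begin{thm}\label{rigid}
Let $\varphi:\Th(Y)\to\Th(X)$ be an isomorphism, where $\dim Y\ge2$.
Then $Y^\varphi$ is stable under $G_X$.
There is an action $g\mapsto f_g$ of $G_X$ on $Y$ by semilinear automorphisms such that $g\cP_y=\cP_{f_g(y)}$ and $g\cB_W=\cB_{f_g(W)}$ for all points $y$ and all closed subsets $W$ of $Y$.
\end{thm}

\begin{proof}
For $g\in G_X$, consider the open subset $U_g:=\{y\in Y\mid g\cP_y\in Y^\varphi\}$.

{\it Step 1. Each point $y\in Y$ lies in $U_g$ for very general $g$.}
Choose an effective ample divisor $D$ with $y\notin D$, and write $\cB_D=\gen N$ and $\cB_{\overline{\{y\}}}=\gen M$.
Then $M\notin\gen N$.
By Corollary \ref{move}, $M\notin\gen{N\oplus gN}$ for very general $g$.
Applying Lemma \ref{ample}(1) on $Y$, we get $\gen{N\oplus gN}\subseteq\cP_y$.
Thus $g^{-1}\cP_y$ is a prime containing $\cB_D$, and it belongs to $Y^\varphi$ by Lemma \ref{ample}(2).
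Replacing $g$ by $g^{-1}$ gives the claim.

{\it Step 2. The group $G_X$ acts birationally on $Y$.}
Let $\eta$ be the generic point of $Y$.
By Lemma \ref{ample}(1), $\cP_\eta$ is a maximal proper thick subcategory.
It is the only one in $Y^\varphi$, as it contains every $\cP_y$.
By Step 1, $g\cP_\eta=\cP_\eta$ for very general $g$, and hence for all $g$.
So $U_g$ is always nonempty, and $g$ induces a homeomorphism $U_g\to U_{g^{-1}}$.
By Theorem \ref{top}, this comes from a semilinear isomorphism $f_g$.
By Remark \ref{unique}, $f_{hg}=f_hf_g$ wherever the right side is defined.
Hence $G_X$ acts on the function field $\CC(Y)$, preserving the subfield $\CC$.

{\it Step 3. We have $U_g=Y$ for every $g$.}
As $Y$ is projective, each valuation ring of $\CC(Y)$ containing $\CC$ has a unique center on $Y$.
The group $G_X$ permutes these rings.
If $R$ has center $y$ and $y\in U_g$, then $gR$ has center $f_g(y)$.

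Now let $g$ and $y$ be arbitrary.
Choose $R$ with center $y$, and let $y'$ be the center of $gR$.
By Step 1, there is $h\in G_X$ with $y'\in U_h$ and $y\in U_{hg}$.
Both $f_h(y')$ and $f_{hg}(y)$ are then the center of $hgR$.
This means that $h\cP_{y'}=hg\cP_y$.
Therefore $g\cP_y=\cP_{y'}$, and $y\in U_g$.

The formula for $g\cB_W$ follows from $\cB_W=\bigcap_{y\notin W}\cP_y$.
\end{proof}

\section{Reconstruction of varieties}

Throughout this section, $\varphi:\Th(Y)\to\Th(X)$ is an isomorphism of partially ordered sets.
We compare the two open subsets $\cS_X(X)$ and $Y^\varphi$ of $\tSpec(X)$.
We say that a thick subcategory of $\dpf(X)$ has {\it full support} if it contains an object with support $X$.

\begin{lem}\label{crit}
Assume that $X$ or $Y$ has dimension at least two.
Let $D_0,\dots,D_m$ be effective ample divisors on $Y$ with empty intersection.
\begin{enumerate}[\rm(1)]
\item
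If every $\cB_{D_i}$ is an ideal, then there is a semilinear isomorphism $f:Y\to X$ such that $\cB_W=\dpf_{f(W)}(X)$ for every specialization-closed subset $W\subseteq Y$.
\item
If there is a nonzero object of $\dpf(X)$ which belongs to each $\cB_{D_i}$ of full support, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $\cB_{D_i}$ is finitely generated, so it equals $\dpf_{Z_i}(X)$ for a closed subset $Z_i$.
Since $\bigcap_i\cB_{D_i}=0$, we have $\bigcap_iZ_i=\emptyset$.
Thus every $\cS_X(x)$ contains some $\cB_{D_i}$, and Lemma \ref{ample}(2) gives $\cS_X(X)\subseteq Y^\varphi$.
This inclusion is a homeomorphism from $X$ onto an open subset $U$ of $Y$.
By Theorem \ref{top}, it comes from a semilinear isomorphism.
So $U$ is proper, and $U=Y$.
Let $f$ be the inverse isomorphism.
Then $\cP_y=\cS_X(f(y))$ for all $y$, and taking intersections gives the formula for $\cB_W$.

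(2) Since $\bigcap_i\cB_{D_i}=0$, some $\cB_{D_i}$ does not have full support.
It is then contained in $\cS_X(\xi)$, where $\xi$ is the generic point of $X$.
By Lemma \ref{ample}(2), $\cS_X(\xi)\in Y^\varphi$.
Hence $\cS_X(X)\cap Y^\varphi$ is homeomorphic to nonempty open subsets of both $X$ and $Y$, and Theorem \ref{top} applies.
\end{proof}

To handle one-dimensional Albanese fibers, we need a lemma about curves.
Let $F$ be a smooth projective curve.
Every object of $\dpf(F)$ is the direct sum of its shifted cohomology sheaves.
Thick subcategories of $\dpf(F)$ correspond bijectively to {\it wide} subcategories of coherent sheaves, that is, to subcategories closed under kernels, cokernels and extensions \cite[Theorem 5.1]{Bru}.
A {\it semibrick} is a set $\Sigma$ of coherent sheaves, each with endomorphism ring $\CC$, with no nonzero morphisms between distinct members.
Its extension closure $\Filt(\Sigma)$ is a wide subcategory in which every object has finite length and whose simple objects are the members of $\Sigma$ \cite[1.2]{Rin}.
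The first paragraph of the proof below follows Elagin--Lunts \cite{EL}.

\begin{lem}\label{curve}
Let $j:F\hookrightarrow X$ be a smooth connected closed curve of genus at least two with trivial normal bundle.
Let $N\in\dpf(X)$ have support $X$.
If the lattice of thick subcategories containing $N$ is distributive, then $j^*N$ generates $\dpf(F)$.
\end{lem}

\begin{proof}
Suppose that $\cC:=\gen{j^*N}$ is a proper subcategory, and let $\cW$ be the corresponding wide subcategory.
It contains a nonzero vector bundle $E$.
If it contained a nonzero torsion sheaf, it would contain some $\cO_x$, hence all $E(mx)$ with $m\in\ZZ$.
Then $\cC$ would contain the ideal generated by $E$, which is $\dpf(F)$.
So $\cW$ consists of vector bundles, and the rank bounds the length of each of its objects.
Thus $\cW=\Filt(\Sigma)$, where $\Sigma$ is the semibrick of simple objects of $\cW$.
This set is nonempty, and it is finite because $\cC$ is finitely generated.

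Fix $S\in\Sigma$.
We claim that for general $\alpha\in\Pic^0(F)$ there are no nonzero morphisms in either direction between $S\otimes\alpha$ and any $S'\in\Sigma$.
For $S'\ne S$, this follows from semicontinuity.
If it failed for $S'=S$, then $\Hom(S,S\otimes\alpha)$ would be one-dimensional for all $\alpha$ in a Zariski neighborhood of $\cO_F$.
By Grauert's theorem, the identity of $S$ would extend to isomorphisms $S\cong S\otimes\alpha$ for general $\alpha$.
Taking determinants shows that this is impossible.

We can therefore choose $\alpha_1,\alpha_2\in\Pic^0(F)$ so that adding the two sheaves $E_1:=S\otimes\alpha_1$ and $E_2:=S\otimes\alpha_2$ to $\Sigma$ gives a semibrick with two more members.
Since the genus is at least two, Riemann--Roch gives $\Ext^1(E_2,E_1)\ne0$.
Let $E_3$ be a nonsplit extension of $E_2$ by $E_1$.
For $i=1,2,3$, the set $\Sigma\cup\{E_i\}$ is a semibrick, and its extension closure corresponds to $\cC_i:=\cC\vee\gen{E_i}$.
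Count composition factors in $\Filt(\Sigma\cup\{E_1,E_2\})$.
In a sheaf of $\cC_3$, the factors $E_1$ and $E_2$ occur equally often.
A sheaf of $\cC_1$ has no factor $E_2$, and a sheaf of $\cC_2$ has no factor $E_1$.
Hence
$$
\cC_3\cap\cC_1=\cC_3\cap\cC_2=\cC.
$$

Set $\cI_i:=\gen{N\oplus j_*E_i}$.
As the normal bundle is trivial, $j^*j_*E_i$ is a nonzero direct sum of shifts of $E_i$.
Thus $j^*\cI_i\subseteq\cC_i$.
We have $\cI_3\subseteq\cI_1\vee\cI_2$, so distributivity gives $\cI_3=(\cI_3\cap\cI_1)\vee(\cI_3\cap\cI_2)$.
It follows that $j^*\cI_3\subseteq\cC$.
Then $E_3\in\cC$, a contradiction.
\end{proof}

We first treat the case where $Y$ has no vector fields.

\begin{prop}\label{novf}
Assume that $\dim Y\ge2$ and that $\Aut^0(Y)$ is trivial.
Let $a:X\to A$ be the Albanese morphism.
\begin{enumerate}[\rm(1)]
\item
If $a$ is finite, then the conclusion of Lemma \ref{crit}{\rm(1)} holds.
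\item
If $X$ is of general type and $\dim a(X)\ge\dim X-1$, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{field} to the action of $G_X$ on $Y$ given by Theorem \ref{rigid}.
Choose effective ample divisors $D_0,\dots,D_m$ on $Y$ with empty intersection, defined over the resulting field $k$.
They are stable under $G_X$, and hence so are the finitely generated subcategories $\cB_{D_i}$.
By Corollary \ref{alb}, each $\cB_{D_i}$ is stable under tensoring with objects of $a^*\dpf(A)$.
If $a$ is finite, they are ideals, and (1) follows from Lemma \ref{crit}(1).

For (2), let $b$ be a general closed point of $a(X)$, so that $a(X)$ is smooth at $b$ and $X\to a(X)$ is smooth over $b$.
Let $j:F\hookrightarrow X$ be a connected component of $a^{-1}(b)$.
Then $F$ is a point or a smooth curve with trivial normal bundle.
In the second case its genus is at least two, because $X$ is of general type.
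Choose $\dim a(X)$ sections of a very ample line bundle on $A$ which restrict to local parameters of $a(X)$ at $b$, and let $K$ be their Koszul complex.
Then $F$ is a connected component of $\Supp a^*K$, and $a^*K$ is a resolution of $\cO_F$ near $F$.
So $\cO_F$ is a direct summand of $a^*K$.

Suppose that $\cB_{D_i}=\gen N$ has full support.
Then $\Supp N=X$, and $j^*N$ generates $\dpf(F)$.
This is clear if $F$ is a point, and follows from Lemmas \ref{ample}(1) and \ref{curve} if $F$ is a curve.
Hence $\cO_F\in\gen{j_*j^*N}$.
Now $j_*j^*N\cong N\otimes\cO_F$ is a direct summand of $N\otimes a^*K\in\cB_{D_i}$.
Thus $\cO_F$ belongs to each $\cB_{D_i}$ of full support, and Lemma \ref{crit}(2) applies.
\end{proof}

It remains to remove the assumption on $\Aut^0(Y)$.
For this we apply the rigidity theorem to $\varphi^{-1}$ as well.

\begin{thm}\label{main}
Let $X$ be of general type with $\dim X\ge2$ and Albanese morphism $a$.
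Let $\varphi:\Th(Y)\to\Th(X)$ be an isomorphism of partially ordered sets.
\begin{enumerate}[\rm(1)]
\item
If $a$ is finite, then there is an isomorphism of schemes $f:Y\to X$ such that $\varphi(\dpf_W(Y))=\dpf_{f(W)}(X)$ for every specialization-closed subset $W\subseteq Y$.
\item
If $\dim a(X)\ge\dim X-1$ and $Y$ is not uniruled, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
\end{thm}

\begin{proof}
As $X$ is of general type, $\Aut^0(X)$ is trivial.
If $Y$ were a curve of positive genus, then Proposition \ref{novf}(1) applied to $\varphi^{-1}$ would give $X\cong Y$, which is absurd.
So either $\dim Y\ge2$ or $Y=\PP^1$.
Put $G:=\Aut^0(Y)$.
By Proposition \ref{novf}, it suffices to prove that $G$ is trivial.

{\it Step 1. The group $G$ is affine.}
By Theorem \ref{rigid} applied to $\varphi^{-1}$, the group $G_Y$ acts on $X$.
By Lemma \ref{field}, it fixes a closed point $x$.
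Write $\varphi^{-1}(\gen{\cO_x})=\gen E$.
This is a minimal nonzero thick subcategory of $\dpf(Y)$, and it is stable under $G_Y$.

Let $a':Y\to\Alb Y$ be the Albanese morphism, and take a closed point $b\in a'(\Supp E)$.
The object $E\otimes a'^*\cO_b$ is nonzero and lies in $\gen E$ by Corollary \ref{alb}.
By minimality it generates $\gen E$, so $a'(\Supp E)=\{b\}$.
Now $\Supp E$ is stable under $G$, and $G$ acts on $\Alb Y$ by translations.
Since it fixes $b$, it acts trivially.
By the Nishi--Matsumura theorem \cite{Mats}, the kernel of $\Aut^0(Y)\to\Alb Y$ is affine.
This proves the claim.

A connected affine group is generated by subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$.
So if $G$ is nontrivial, then $Y$ is uniruled.
This proves (2).
From now on, we assume that $a$ is finite and $G$ is nontrivial, and derive a contradiction.

{\it Step 2. There are an open subset $Y^\circ\subseteq Y$, a smooth proper morphism $\pi:Y^\circ\to Z$ onto a smooth variety with rationally connected fibers of positive dimension, and a closed fiber $W=\pi^{-1}(z)$ such that $\cB_W$ is stable under $G_X$.}

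If $Y=\PP^1$, take $W=Y$.
Otherwise, apply Lemma \ref{field} to the action of $G_X$ on $Y$, and let $k$ be the resulting field.
Let $\pi:Y^\circ\to Z$ be the maximal rationally connected fibration, taken over $k$ and shrunk so that $\pi$ and $Z$ are smooth \cite[IV.5]{Kol}.
The base $Z$ is not uniruled \cite[Corollary 1.4]{GHS}.
So $\pi$ contracts the general orbits of each subgroup $\mathbb G_a$ or $\mathbb G_m$ of $G$.
Hence $\pi(gy)=\pi(y)$ whenever $g\in G$ and $y,gy\in Y^\circ$.
The fibers of $\pi$ are closed in $Y$ and the orbits of $G$ are irreducible, so every closed fiber is stable under $G$.
In particular, the fibers have positive dimension.
Let $z$ be a $k$-point of $Z$.
Then $W=\pi^{-1}(z)$ is stable under $G_X$ by Lemma \ref{field}, and so is $\cB_W$.

{\it Step 3. The contradiction.}
Put $\cC:=\dpf_W(Y)=\dpf_W(Y^\circ)$.
Let $H$ be a very ample line bundle on $Y$.
For $0\le i\le\dim Y$, consider the adjoint functors
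$$
\iota_i:=\pi^*(-)\otimes H^{\otimes i}:\dpf_{\{z\}}(Z)\to\cC,\qquad
\rho_i:=\pi_*(-\otimes H^{\otimes-i}):\cC\to\dpf_{\{z\}}(Z).
$$
As the fibers are rationally connected, $\pi_*\cO_{Y^\circ}\cong\cO_Z$, and $\iota_i$ is fully faithful.
Let $\cC_i$ be the kernel of $\rho_i$.
It has the following three properties.
\begin{enumerate}[\rm(i)]
\item
It is finitely generated, namely by the cone of $\iota_i\rho_iM\to M$ for a generator $M$ of $\cC$.
\item
It is a maximal proper thick subcategory of $\cC$, because $\cC/\cC_i\cong\dpf_{\{z\}}(Z)$ has exactly two thick subcategories.
\item
We have $\bigcap_i\cC_i=0$.
Indeed, $\Hom^*(H^{\otimes i},M)=0$ for $M\in\cC_i$, and the $H^{\otimes i}$ generate $\dpf(Y)$.
\end{enumerate}
By (i), (ii), Step 2 and Corollary \ref{max}, each $\varphi(\cC_i)$ is stable under $G_X$.
Since $a$ is finite, Corollary \ref{alb} shows that
$$
\varphi(\cC)=\dpf_V(X),\qquad\varphi(\cC_i)=\dpf_{V_i}(X)
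$$
for closed subsets $V_i\subsetneq V\subseteq X$.
By (ii), $V=V_i\cup\{x_i\}$ for any closed point $x_i\in V\setminus V_i$.
By (iii), $\bigcap_iV_i=\emptyset$.
Hence $V$ is finite, and $\cC$ has only finitely many thick subcategories by Theorem \ref{std}(3).
But $\cC$ contains the distinct subcategories $\gen{\cO_y}$ for the infinitely many closed points $y\in W$.
This contradiction completes the proof.
\end{proof}

Taking $Y=X$ shows that the ideals are characterized by their position in the lattice.

\begin{cor}
Let $X$ be as in Theorem \ref{main}{\rm(1)}.
Every automorphism of $\Th(X)$ preserves the thick ideals and the Balmer spectrum, and acts on the latter through an automorphism of the scheme $X$.
\end{cor}

Birational smooth projective varieties with ample canonical bundles are isomorphic, and so are birational minimal surfaces of general type.
Theorem \ref{main}(2) therefore gives the following.

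\begin{cor}
Assume that $\Th(X)\cong\Th(Y)$ and that one of the following holds.
\begin{enumerate}[\rm(1)]
\item
Both $\omega_X$ and $\omega_Y$ are ample, $\dim X\ge2$, and the Albanese image of $X$ has dimension at least $\dim X-1$.
\item
Both $X$ and $Y$ are minimal surfaces of general type, and $H^1(X,\cO_X)\ne0$.
\end{enumerate}
Then $X$ and $Y$ are isomorphic as schemes.
\end{cor}

\begin{rem}
The lattice does not determine the derived category of every variety.
On an elliptic curve, the nonzero proper thick subcategories correspond to the nonempty sets of stable sheaves of a common slope; see \cite{EL,HO}.
Hence all complex elliptic curves have isomorphic lattices.
They are distinguished as schemes by the structure sheaf which Matsui \cite{Mat23} defines on the triangular spectrum.
\end{rem}

\section{Lattices of localizing subcategories}

Let $\Loc(X)$ be the collection of localizing subcategories of $\dqc(X)$, ordered by inclusion.
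It need not be a set, but only a set of its members will be used.
Write $\loc(\cB)$ for the localizing subcategory generated by $\cB$.
By \cite[Lemma 2.2]{Nee92b}, we have $\loc(\cB)\cap\dpf(X)=\cB$ for $\cB\in\Th(X)$.
So $\loc$ identifies $\Th(X)$ with the members of $\Loc(X)$ generated by perfect complexes.
We say that an isomorphism $\varphi:\Th(Y)\to\Th(X)$ {\it extends} if it is the restriction of an order isomorphism $\Phi:\Loc(Y)\to\Loc(X)$.

Two subcategories $\cA$ and $\cB$ are {\it orthogonal} if $\Hom^*(\cA,\cB)=0=\Hom^*(\cB,\cA)$.
The larger lattice detects this relation, because it contains the complements provided by Bousfield localization.

\begin{lem}\label{orth}
If $\varphi$ extends and $\cA,\cB\in\Th(Y)$ are orthogonal, then $\varphi(\cA)$ and $\varphi(\cB)$ are orthogonal.
\end{lem}

\begin{proof}
Put $\cA':=\loc(\varphi(\cA))$ and $\cB':=\loc(\varphi(\cB))$, and set
$$
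\cC':=\{M\in\cA'\vee\cB'\mid\Hom^*(\varphi(\cA),M)=0\}.
$$
This subcategory is localizing, since $\varphi(\cA)$ consists of compact objects.
We have $\cA'\cap\cC'=0$, and the localization triangles for $\cA'$ show that $\cA'\vee\cC'=\cA'\vee\cB'$.
Hence $\cC:=\Phi^{-1}(\cC')$ satisfies
$$
\loc(\cA)\cap\cC=0,\qquad\loc(\cA)\vee\cC=\loc(\cA)\vee\loc(\cB).
$$
By compactness, $\loc(\cA)$ and $\loc(\cB)$ are orthogonal.
So every object of their join is the direct sum of an object of $\loc(\cA)$ and an object of $\loc(\cB)$.
As $\cC$ is closed under direct summands, the first equality gives $\cC\subseteq\loc(\cB)$.
The second then gives $\cC=\loc(\cB)$.
Therefore $\cC'=\cB'$, and $\Hom^*(\varphi(\cA),\varphi(\cB))=0$.
Exchanging $\cA$ and $\cB$ gives the other vanishing.
\end{proof}

\begin{thm}\label{main2}
Assume that $\dim X\ge2$, and let $\varphi:\Th(Y)\to\Th(X)$ be an isomorphism which extends.
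\begin{enumerate}[\rm(1)]
\item
If $\omega_X$ or $\omega_X^{-1}$ is ample, then $X$ and $Y$ are isomorphic as schemes, and $\varphi$ restricts to a bijection between the thick ideals.
\item
If $\omega_X$ or $\omega_X^{-1}$ is big, then $X$ and $Y$ are birational as schemes.
\end{enumerate}
\end{thm}

\begin{proof}
Let $y\in Y$ be a closed point, and write $\cB_{\{y\}}=\gen E$.
Denote by $E^\perp$ and ${}^\perp E$ the right and left orthogonals of $E$ in $\dpf(X)$.
Both contain $\cP_y$ by Lemma \ref{orth}, and neither contains $E$.
By Lemma \ref{ample}(1), every thick subcategory strictly containing $\cP_y$ contains $E$.
Hence $E^\perp=\cP_y={}^\perp E$.
Serre duality now gives
$$
\cP_y=E^\perp={}^\perp(E\otimes\omega_X)=({}^\perp E)\otimes\omega_X=\cP_y\otimes\omega_X.
$$
Choose effective ample divisors $D_0,\dots,D_m$ on $Y$ with empty intersection.
Each $\cB_{D_i}$ is the intersection of the $\cP_y$ over the closed points $y\notin D_i$.
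It is therefore stable under tensoring with $\omega_X$ and $\omega_X^{-1}$.
In case (1) it is an ideal, and we conclude by Lemma \ref{crit}(1).

In case (2), let $L$ be whichever of $\omega_X$ and $\omega_X^{-1}$ is big.
By Kodaira's lemma, a positive power of $L$ has a nonzero section $s$ whose divisor is the sum of an effective ample divisor and an effective divisor.
The open set $X_s$ is then affine.
Fix a closed point $x\in X_s$.
Every regular function on $X_s$ is a section of a power of $L$ divided by a power of $s$.
So there are finitely many sections of powers of $L$ whose only common zero in $X_s$ is $x$.
Let $K$ be their Koszul complex.
If $N\in\cB_{D_i}$ has support $X$, then $N\otimes K$ lies in $\cB_{D_i}$, and $x$ is an isolated point of its support.
Thus $N\otimes K$ has a nonzero direct summand supported at $x$, and $\cO_x\in\cB_{D_i}$ by Theorem \ref{std}(3).
We conclude by Lemma \ref{crit}(2).
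\end{proof}

\begin{rem}
The extension of $\varphi$ was used only through Lemma \ref{orth}.
So Theorem \ref{main2} holds for every isomorphism $\Th(Y)\to\Th(X)$ which sends orthogonal pairs to orthogonal pairs.
We do not know whether all isomorphisms have this property.
\end{rem}

\end{document}
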